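# Discrete uniformization of sphere packings on 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sphere packing on a triangulated 3-manifold is determined by its Cooper–Rivin curvature. However, constant curvature packings need not exist, and tetrahedra can degenerate under the combinatorial Yamabe flow. We introduce a canonical Delaunay surgery that removes both obstructions. The discrete conformal class of every triangulation of every closed connected 3-manifold then contains a constant curvature packing, unique up to scale. The Yamabe flow with surgery satisfies the maximum principle and converges to it exponentially fast from any initial radii. We also determine the image of the curvature map in hyperbolic background, and show that the volume-normalized Regge action attains its minimum in every such class.

## 1. Introduction

### 1.1. The problem and previous results

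Let $M$ be a closed connected 3-manifold with a simplicial triangulation $T$ and vertex set $V$. Let $d_i$ be the number of tetrahedra at $i\in V$, and write $\mathbb R_+=(0,\infty)$.

Cooper and Rivin [CR] assign radii $r\in\mathbb R_+^V$ and edge lengths $r_i+r_j$. If all tetrahedra are nondegenerate, this defines a piecewise flat or piecewise hyperbolic metric. Its scalar curvature is
$$K_i=4\pi-\Omega_i,$$
where $\Omega_i$ is the total solid angle at $i$. Xu [X] proved their conjecture that $K$ determines $r$, up to scale in the flat case. This is the uniqueness half of a three-dimensional Andreev–Thurston theorem.

The existence half is the *combinatorial Yamabe problem* of Glickenstein [G1]: find a packing of constant curvature, for instance by the flow $\dot r_i=-K_ir_i$. The best previous results I know are the following.

- Glickenstein [G1, G2] proved convergence of the flow assuming that it is nonsingular, and a maximum principle under additional hypotheses.
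- Ge, Jiang and Shen [GJS] continued the flow through *virtual* packings, whose tetrahedra need not be realizable. They proved convergence when all $d_i$ are equal, and under an energy condition when a solution is assumed to exist. They obtained a real or virtual solution when all $d_i\le 11$. They name the description of the image of the curvature map as their ultimate aim.
- In hyperbolic background, Ge and Hua [GH] found a real or virtual packing with $K=0$ when all $d_i\ge23$. They showed that none exists when all $d_i\le22$.

More recent work treats rigidity [HHL, HXZ] and well-posedness on infinite triangulations [J]. All these papers keep the triangulation fixed, and in that setting there is no general existence theorem (Proposition E). On surfaces, Gu, Luo, Sun and Wu [GLSW] overcame the analogous obstruction by Delaunay surgery. We construct such a theory for three-dimensional sphere packings.

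### 1.2. The discrete conformal class

A *packed cell* is a compact convex 3-dimensional Euclidean polyhedron with a ball centred at each vertex. The balls must have disjoint interiors and be orthogonal to a common sphere, the *orthosphere*. A Cooper–Rivin tetrahedron is a packed cell, whose orthosphere is the sphere tangent to its six edges. Two balls with radii $r,r'$ and centres at distance $\ell$ have *inversive distance* $I$, where
$$\ell^2=r^2+r'^2+2Irr'.$$

A *packing complex* is a decomposition of $M$ into finitely many packed cells, glued isometrically face to face, with vertex set $V$ and one radius $r_i$ at each vertex. Different faces of one cell may be identified. The complex is *Delaunay* if, at every 2-face, the signed distances to the centres of the two adjacent orthospheres have nonnegative sum. Each distance is counted positively towards its own cell. This is the usual weighted Delaunay condition [G3].

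As in [GLSW], we allow two moves between Delaunay packing complexes.

- **Conformal change:** vary the radii, keeping the cell structure and all inversive distances within each cell.
- **Surgery:** keep the metric and radii, and subdivide cells without adding vertices, or undo such a subdivision.

The *discrete conformal class* $[T]$ consists of the metrics with radii obtained by finitely many moves from the packing $r\equiv1$ on $T$. Metrics are taken up to isometries fixing $V$. Curvature still means $K_i=4\pi-\Omega_i$.

### 1.3. Results

**Theorem A.** *For every $r\in\mathbb R_+^V$, the class $[T]$ contains exactly one metric $g_r$ with radii $r$. It has the following properties.*

1. *For $i\ne j$ we have $\operatorname{dist}(i,j)\ge r_i+r_j$, with equality exactly when $ij$ is an edge of $T$. Thus the metric balls form a packing whose tangency graph is the 1-skeleton of $T$.*
2. *The edges of $T$ remain edges. All other edges have cone angle at least $2\pi$.*
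3. *The metric $g_r$ is the Cooper–Rivin metric if, for all adjacent tetrahedra $ijlm$ and $i'jlm$,*
$$\frac1{r_i}+\frac1{r_{i'}}\le2\Big(\frac1{r_j}+\frac1{r_l}+\frac1{r_m}\Big).\tag{1}$$
*This holds, for example, when adjacent radii differ by a factor of at most $3$.*

From now on $\Omega(r)$ and $K(r)$ refer to $g_r$.

**Theorem B (uniformization).** *For every $a\in\mathbb R_+^V$ there is an $r$, unique up to scale, such that $\Omega(r)$ is proportional to $a$. In particular, $[T]$ contains a metric of constant curvature $K_T$, unique up to scale.*

*For any initial radii, the normalized Yamabe flow*
$$\dot r_i=(\lambda-K_i)r_i,\qquad \lambda=\frac{\sum_j K_jr_j}{\sum_j r_j},$$
*has a unique solution for all positive time, with finitely many surgeries in each bounded time interval. Along it, $\max K$ is nonincreasing and $\min K$ is nondecreasing. It converges exponentially fast to a constant curvature metric.*

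Define $\Lambda(a)>0$ by $\Omega(r)=\Lambda(a)a$. Applying the maximum principle from $r\equiv1$ gives
$$4\pi-\omega\max_i d_i\le K_T\le4\pi-\omega\min_i d_i,\qquad \omega=3\arccos\tfrac13-\pi,$$
where $\omega$ is the solid angle of a regular tetrahedron.

For hyperbolic background, take the flat metric with radii $\tanh r_i$. Replace each cell by the hyperbolic polyhedron with radii $r_i$ and the same inversive distances, meaning that
$$\cosh\ell=\cosh r\cosh r'+I\sinh r\sinh r'.\tag{2}$$
We show that these polyhedra always exist. The resulting metric is the hyperbolic Cooper–Rivin metric when (1) holds with $\coth r$ in place of $1/r$. Let $\Omega^H(r)$ be its total solid angles.

**Theorem C.** *The map $\Omega^H$ is a homeomorphism from $\mathbb R_+^V$ onto $\{a\in\mathbb R_+^V:\Lambda(a)>1\}$. In particular, one of these hyperbolic packings has zero curvature if and only if $K_T<0$.*

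*For $a\in\mathbb R_+^V$, every solution of $\dot r_i=(\Omega_i^H-a_i)\sinh r_i$ exists for all positive time. It converges exponentially fast to $(\Omega^H)^{-1}(a)$ if $\Lambda(a)>1$, and tends to $0$ otherwise.*

Since $22<4\pi/\omega<23$, the thresholds of [GH] reappear here. The criterion now covers every triangulation, and the solution is never virtual.

Finally, let $\mathcal E(r)=\sum_e(2\pi-\theta_e)\ell_e$ be the Regge action of $g_r$, where $\theta_e$ and $\ell_e$ are the cone angle and length of the edge $e$. It is the discrete Einstein–Hilbert functional (see [G4]). Under (1) it equals the Cooper–Rivin functional $\sum K_ir_i$.

**Theorem D.** *The function $\mathcal E$ is convex on $\mathbb R_+^V$ and has a unique minimum on $\{\sum r_i=1\}$. The Yamabe functional $\mathcal E(r)/\operatorname{Vol}(g_r)^{1/3}$ attains its minimum on $[T]$.*

**Proposition E.** *Every $M$ has infinitely many triangulations that carry no Euclidean Cooper–Rivin packing of constant curvature.*

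**Scope.** A Cooper–Rivin packing violating (1) is not Delaunay and in general differs from $g_r$. We do not describe the curvature image for a fixed triangulation. We also do not claim that the total number of surgeries is finite, or that the minimizers in Theorem D are the metric of Theorem B.

**Method.** We unfold $T$ onto the Apollonian packing in Minkowski space and take a convex hull. The main point is that $\Omega_i$ equals, up to a constant, the area of a convex surface in a hyperbolic 3-manifold. This surface moves monotonically with the radii.

The hull construction follows Epstein–Penner [EP] and Kojima [K], and the duality is of the kind used in [RH]. For surfaces, the link between discrete conformality and hyperbolic geometry is developed in [BPS, GLSW, BL]. Our use of the maximum principle follows [CL].

## 2. Unfolding the triangulation

Give $\mathbb R^4$ the form of signature $(3,1)$ defined by $\langle e_\alpha,e_\alpha\rangle=1$ and $\langle e_\alpha,e_\beta\rangle=-1$ for $\alpha\ne\beta$. Declare $e_1+\dots+e_4$ future timelike, and let $\mathbb H^3$ be the future unit hyperboloid.

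The reflections in the facets of the cone spanned by $e_1,\dots,e_4$ generate the Apollonian group. The images of this cone are called *chambers*. Let $U$ be their union, and let $\mathcal S$ be the set of images of the $e_\alpha$. Adjacent chambers have generators $s,s_1,s_2,s_3$ and $s',s_1,s_2,s_3$, where
$$s+s'=2(s_1+s_2+s_3).\tag{3}$$

We use three classical facts. The first comes from the Tits cone theorem for the free product of four groups of order two [H, §5.13]. The second describes the Apollonian circle packing [GLMWY]. The third is the tiling of a plane by reflections of an ideal triangle.

- **(F1)** The chambers form a simplicial fan whose adjacency graph is the 4-regular tree. The chambers containing a given face form a subtree. The union of the chambers of any subtree is convex. In particular $U$ is convex.
- **(F2)** Distinct $s,s'\in\mathcal S$ satisfy $I(s,s'):=-\langle s,s'\rangle\ge1$. Equality holds exactly when they lie in a common chamber. We then call $\{s,s'\}$ an *old edge*.
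- **(F3)** The plane $H_s=s^\perp\cap\mathbb H^3$ is tiled by ideal triangles, one with vertices $s+s_1,s+s_2,s+s_3$ for each chamber with generators $s,s_1,s_2,s_3$.

By (F2), all causal vectors in $U$ are future directed.

Identify one chamber with the cone over a tetrahedron of $T$, and continue across triangles. On adjacency graphs this gives the universal covering of the dual graph of $T$. Its deck group $\Gamma$ is free. It preserves the relations (3), so it acts by linear isometries preserving $\mathbb Z^4$. Being discrete and torsion free, it acts freely on $\mathbb H^3$. Since vertex and edge links in $T$ are connected,
$$M=(U\setminus0)/(\mathbb R_+\times\Gamma),\qquad V=\mathcal S/\Gamma.$$

We regard functions on $V$ as functions on $\mathcal S$. If $s$ lies over $i$ and has stabilizer $\Gamma_s$, then $H_s/\Gamma_s$ has area $\pi d_i$. The stabilizer $\Gamma_e$ of an old edge $e=\{s,s'\}$ is infinite cyclic. It fixes $s$ and $s'$, and is parabolic with fixed null vector $s+s'$.

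Put $h_s(w)=-\langle w,s\rangle$. If $w=\sum x_\alpha s_\alpha$ in the generators of a chamber, then
$$4x_\alpha=\sum_{\beta\ne\alpha}h_{s_\beta}(w)-h_{s_\alpha}(w).$$
So $w$ lies in the chamber exactly when none of its four values $h_{s_\alpha}(w)$ exceeds the sum of the other three.

**Lemma 1.** *Suppose $h_s(w)\ge m>0$ for all $s\in\mathcal S$. Then $w$ is future timelike and lies in some chamber $C$. If the nearest chamber containing $s$ is at distance $n$ from $C$ in the tree, then $h_s(w)\ge4m(n-1)$.*

*Proof.* Each step of a non-backtracking path in the tree introduces one generator. Suppose that this generator has the largest value $h$ in its chamber. The next step retains it, and by (3) introduces a generator of value at least $2(h+2m)-h=h+4m$. That value is again the largest in its chamber.

Start in any chamber. While some value exceeds the sum of the other three, replace the corresponding generator. The sum of the four values strictly decreases, so the path does not backtrack. Read backwards, each step introduces the largest value of its chamber. If the path has $n$ steps, the starting chamber therefore has a value at least $4m(n-1)$. So the process stops, at a chamber $C$ containing $w$. There $-\langle w,w\rangle=\sum x_\alpha h_{s_\alpha}(w)>0$.

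By (3), any step out of $C$ introduces a value at least the sum of the three retained values. The first paragraph now gives the estimate. ∎

## 3. The metrics $g_r$

### 3.1. The convex hull

Fix $t\in\mathbb R_+^V$. We take $t=r$ in flat background and $t=\tanh r$ in hyperbolic background. Put $k_s=1/t_s$ and $p_s=t_ss$, and define
$$P_k=\{w:h_s(w)\ge k_s\text{ for all }s\in\mathcal S\},\qquad A(w)=\{s:h_s(w)=k_s\}.$$
The closed convex set $P_k$ contains all large multiples of $e_1+\dots+e_4$. By Lemma 1 it consists of future timelike vectors.

**Lemma 2.** *The set $P_k$ is locally a polyhedron. Its normal cones $\operatorname{cone}A(w)$, for $w\in P_k$, form a $\Gamma$-invariant fan $\operatorname{Del}(k)$ with support $U$. Each cone is covered by finitely many chambers, and each chamber by finitely many cones. Every $s\in\mathcal S$ and every old edge spans a cone of the fan. Only finitely many fans occur as $k$ ranges over a compact subset of $\mathbb R_+^V$.*

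*Proof.* Let $w\in P_k$. In an orthonormal frame with time axis $w$, the Euclidean norm of $s\in\mathcal S$ is at most a constant times $h_s(w)$. Hence $h_s(w')\ge h_s(w)/2$ for all $s$ when $w'$ is near $w$. By Lemma 1, only finitely many constraints matter near $w$. So $P_k$ is locally a polyhedron, and its normal cones meet in common faces.

Lemma 1 also gives an $n_0$, depending only on an upper bound for $\max k/\min k$, such that $A(w)$ lies in the chambers within distance $n_0$ of a chamber containing $w$. By (F1), those chambers cover $\operatorname{cone}A(w)$. Thus only finitely many cones meet the interior of a given chamber. Since there are finitely many chambers modulo $\Gamma$, the last assertion follows as well.

Let $q$ be interior to a chamber. Then $-\langle\cdot,q\rangle$ is a positive combination of four coordinates $h_s$, all positive on $P_k$. It is therefore proper on $P_k$ and attains its minimum at a vertex $w$. By Farkas' lemma, $q\in\operatorname{cone}A(w)$. Taking closures, each chamber is covered by finitely many 4-dimensional cones.

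By (F2), $\langle s,\cdot\rangle$ is positive on $s$ and negative on the rest of $\mathcal S$. For an old edge, $\langle s+s',\cdot\rangle$ vanishes on $s,s'$ and is negative on the rest. So $s$ and $\{s,s'\}$ span faces of $U$, and hence cones of the fan. ∎

For each vertex $w$ of $P_k$, form the *cell* $\operatorname{conv}\{p_s:s\in A(w)\}$. It lies in the spacelike hyperplane $\langle w,\cdot\rangle=-1$, so it is a Euclidean polyhedron. The union $X$ of the cells meets each ray of $U$ once. By Lemma 2, $X/\Gamma$ is a finite polyhedral complex, and radial projection to $M$ is a continuous bijection. It is therefore a homeomorphism. For $t=r$, this defines the metric $g_r$.

Let $o$ be the point of a cell's hyperplane that is proportional to $w$. On this hyperplane,
$$\langle q,q\rangle=|q-o|^2+\langle o,o\rangle.$$
Also $\langle p_s,p_s\rangle=t_s^2$ and $|p_s-p_{s'}|^2=t_s^2+t_{s'}^2+2I(s,s')t_st_{s'}$. So the cell is a packed cell with radii $t_s$ and inversive distances $I(s,s')$. Its orthosphere is the section of the light cone, with centre $o$.

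For a face $f$ of $X$ of positive dimension, let $\nu_f$ be the point of its affine span that is orthogonal to all directions in $f$. It minimizes $\langle q,q\rangle$ on that span. For an old edge, $\nu_f$ is a positive multiple of $s+s'$. For any other face, the sum of the generators $s$ is timelike by (F2). Hence $\nu_f$ is future timelike, and $f$ has trivial stabilizer in $\Gamma$.

Each 2-face of $X$ borders two cells, so all edges of $P_k$ are bounded. As $P_k$ contains no line, each of its faces is the convex hull of its vertices.

### 3.2. Identification with the class $[T]$

By a *subdivision* $\mathcal D$ we mean a $\Gamma$-invariant subdivision of $U$ into finitely many orbits of convex cones, each spanned by finitely many elements of $\mathcal S$, and meeting along common facets.

**Lemma 3.** *A subdivision $\mathcal D$ refines $\operatorname{Del}(k)$ if and only if each maximal cone $\sigma$ has a vector $w_\sigma$ such that*

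*(i) $h_s(w_\sigma)=k_s$ for the generators $s$ of $\sigma$, and*

*(ii) $h_s(w_\sigma)\ge k_s$ for the other generators $s$ of the cones sharing a facet with $\sigma$.*

*In that case, $\operatorname{Del}(k)$ is obtained by merging cones across the facets where equality holds in (ii).*

*Proof.* Necessity is clear. Conversely, consider the function equal to $-\langle w_\sigma,\cdot\rangle$ on each $\sigma$. By (i) and (ii) it is continuous and concave across facets, hence concave along generic segments in the convex set $U$. So each linear piece dominates it everywhere. Evaluating at $s$ gives $w_\sigma\in P_k$. Adjacent cones lie in the same cone of $\operatorname{Del}(k)$ exactly when their vectors $w_\sigma$ agree. ∎

For fixed $\mathcal D$, conditions (i) and (ii) are finitely many linear conditions on $k$. They define a relatively closed polyhedral cone $\Pi(\mathcal D)\subset\mathbb R_+^V$. These cones form a locally finite cover, by Lemma 2 and because each $\operatorname{Del}(k)$ has finitely many refinements.

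Call the sets $\Pi(\operatorname{Del}(k))$ with nonempty interior the *parameter cones*. Their union is closed and dense, so they still cover $\mathbb R_+^V$. In the interior of each, the inequalities (ii) are strict, so $\operatorname{Del}$ is constant there.

Next we check that **if (i) holds with all $w_\sigma$ timelike, then (ii) is the Delaunay condition.** Let cells $\sigma,\sigma'$ share a 2-face $f$, with inward unit normals $\xi,\xi'$. The plane orthogonal to $f$ has an orthonormal basis $n,\hat\nu$, where $\nu_f=|\nu_f|\hat\nu$, in which
$$\xi=\cosh\alpha\,n+\sinh\alpha\,\hat\nu,\qquad \xi'=-\cosh\alpha'\,n+\sinh\alpha'\,\hat\nu.$$
The signed distance from $f$ to the centre $o$ of $\sigma$ is $\langle o-\nu_f,\xi\rangle=|\nu_f|\sinh\alpha$, and similarly for $\sigma'$. On the other hand, $-\langle w_\sigma,\xi'\rangle$ is a positive multiple of $\sinh(\alpha+\alpha')$. Both conditions therefore say that $\alpha+\alpha'\ge0$. Equality means that the two cells lie in one hyperplane.

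*Proof of Theorem A: existence, uniqueness and (3).* For the fan of chambers, (i) is automatic, and (3) turns (ii) into (1). This proves part (3), and shows that $g_{\mathbf 1}$ is the initial packing.

The segment from $\mathbf 1$ to $k$ is a finite union of segments, each lying in a parameter cone. Each of these gives a conformal change. At a junction $k'$, both subdivisions refine $\operatorname{Del}(k')$, so they are related by surgeries. Hence $g_r\in[T]$.

For uniqueness, consider the complexes obtained from a refinement $\mathcal D$ of some $\operatorname{Del}(k)$. We show that this family is closed under both moves. It is clearly closed under subdividing.

Suppose some cells are merged into a packed cell $\sigma$. They share its orthosphere, so the Delaunay sums vanish on the faces between them. Their lifts to $X$, continued across these faces, stay in one hyperplane. They therefore form a copy of $\sigma$ inside a cell of $\operatorname{Del}(k)$.

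Now make a conformal change to radii $r'$. Embed a new cell, whose orthosphere has centre $o$ and radius $R$, into standard Minkowski space by $q\mapsto(q-o,R)$. Its vertices then have the same Gram matrix as the vectors $r'_ss$. Both families span, so they differ by a linear isometry. Hence (i) holds for $k'=1/r'$ with timelike $w_\sigma$, and the Delaunay condition gives (ii). By Lemma 3, $\mathcal D$ refines $\operatorname{Del}(k')$, and the new metric is $g_{r'}$. ∎

For example, when (1) begins to fail at a single triangle, (3) shows that the surgery is a 2–3 move. The new edge has inversive distance $7$.

### 3.3. Proof of Theorem A(1)

A shortest path in a finite polyhedral complex consists of finitely many segments [BH, Chapter I.7]. By splitting it at vertices, it suffices to treat a shortest path from $i$ to $j\neq i$ that meets no other vertex. Lift it to a unit speed shortest path $\gamma:[0,\ell]\to X$, and put $\psi=\langle\gamma,\gamma\rangle$.

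We claim that $\psi(x)-x^2$ is concave. On each segment $\psi''=2$. Let $q$ be a break point, interior to a face $f$, and let $\xi_1,\xi_2$ be the unit vectors pointing away from $q$ along $\gamma$. Put $\eta=\xi_1+\xi_2$. Moving $q$ within $f$ shows that $\eta$ is orthogonal to $f$. So the jump of $\psi'$ is $2\langle q,\eta\rangle=2\langle\nu_f,\eta\rangle$. We must show that this is nonpositive.

If $f$ is an old edge, then $\langle\nu_f,\cdot\rangle$ is nonpositive on $U$ and vanishes at $q$, which suffices.

Otherwise $\nu_f$ is future timelike. Near $q$, the set $X$ is a level set of the minimum of finitely many functions $-\langle w_\sigma,\cdot\rangle$. This minimum strictly increases in future causal directions. So $X$ is locally a graph in every timelike direction, and $\delta=\xi_1-\xi_2$ is spacelike.

Project the chord joining $q+\varepsilon\xi_1$ and $q+\varepsilon\xi_2$ onto $X$, along a timelike direction orthogonal to $\delta$. The image has length at most $\varepsilon|\delta|$, so minimality forces $|\delta|\ge2$. Therefore $\langle\eta,\eta\rangle=4-|\delta|^2\le0$. Since also $\langle w_\sigma,\eta\rangle\le0$, the vector $\eta$ is future causal or zero. This proves the claim.

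In a chamber, $\langle q,q\rangle=\sum_\alpha x_\alpha(2x_\alpha-\sum_\beta x_\beta)$. So wherever $\langle q,q\rangle>0$, some barycentric coordinate of $T$ exceeds $1/2$. The open subsets of $M$ where this happens are disjoint for different vertices. Hence $\psi(\kappa\ell)\le0$ for some $\kappa\in(0,1)$. Concavity gives
$$0\ge(1-\kappa)r_i^2+\kappa r_j^2-\kappa(1-\kappa)\ell^2,$$
and so
$$\ell^2\ge\frac{r_i^2}{\kappa}+\frac{r_j^2}{1-\kappa}\ge(r_i+r_j)^2.$$

If equality holds, then $\psi(x)-x^2$ is affine, so $\psi(x)=(x-r_i)^2$. At $\gamma(r_i)$ the barycentric coordinates of $i$ and $j$ are then both at least $1/2$, so $ij$ is an edge of $T$. Conversely, an old edge has length $r_i+r_j$. ∎

## 4. Solid angles as hyperbolic areas

Fix $s\in\mathcal S$ over $i$, and a number $c\ge1$. Let $L$ be the self-adjoint map that multiplies $s$ by $c$ and fixes $s^\perp$. For $s'\ne s$, with $I=I(s,s')$, put
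$$y_{s'}=s'+Is,\qquad b_{s'}=c\,(I+t_s/t_{s'}),\qquad v_{s'}=y_{s'}-b_{s'}s=L(p_{s'}-p_s)/t_{s'}.\tag{4}$$
Here $y_{s'}\in s^\perp$ is future causal, $b_{s'}>1$, and $v_{s'}$ is spacelike.

For a cell $\sigma$ at $p_s$, the vectors $v_{s'}$ of its other vertices span a cone in $(L^{-1}w_\sigma)^\perp$. This space is Euclidean because $L^{-1}w_\sigma$ is timelike. Let $G_i(t,c)$ be the sum of the solid angles of these cones, modulo $\Gamma_s$. It is unchanged by scaling $t$. We claim that
$$\Omega_i(r)=G_i(r,1),\qquad \Omega^H_i(r)=G_i(\tanh r,\cosh r_i).\tag{5}$$

The first identity is clear. For the second, add an orthogonal basis vector $e_0$ with $\langle e_0,e_0\rangle=-1$, and set
$$\hat p_s=\cosh r_s\,(e_0+p_s)=\cosh r_s\,e_0+\sinh r_s\,s.$$
For the vertices of $\sigma$, these are unit timelike vectors in $(w_\sigma-e_0)^\perp$, a space of signature $(3,1)$. Their products are given by (2). So they span a hyperbolic polyhedron projectively equivalent to $\sigma$, and these polyhedra glue to $M$.

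The space $\hat p_s^{\perp}$ is spanned by $s^\perp\subset\mathbb R^4$ and the unit vector $\hat s=\sinh r_s\,e_0+\cosh r_s\,s$. The projection of $\hat p_{s'}$ to this space is $\sinh r_{s'}\,(y_{s'}-b_{s'}\hat s)$, with $c=\cosh r_s$. This proves (5).

An edge $e=\{s,s'\}$ of $X$ is dual to a 2-face of $P_k$. Apply $L^{-1}$ to that face and project radially to $\mathbb H^3$. The result is a convex polygon $F_e$ in the plane $v_{s'}^\perp$. Call the union of the $F_e$, over all edges at $s$, the *roof*. Each point $x$ of the roof satisfies
$$h_s(x)>0,\qquad \max_{s'\ne s}\langle x,v_{s'}\rangle=0.\tag{6}$$

**Lemma 4.** $G_i(t,c)=\operatorname{Area}(\mathrm{roof}/\Gamma_s)-\pi d_i$.

*Proof.* The roof has one vertex $x_\sigma$, proportional to $L^{-1}w_\sigma$, for each cell $\sigma$ at $p_s$. By (6), its tangent cone there bounds the polar of the cone associated with $\sigma$. So the exterior angle of $F_e$ at $x_\sigma$ is the dihedral angle of the latter cone along $e$. Let $\theta_e$ be the sum of these angles modulo the stabilizer $\Gamma_e$.

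The polygon $F_e$ is the convex hull of finitely many $\Gamma_e$-orbits of points. If $e$ is not old, it is compact. If $e$ is old, then $F_e/\Gamma_e$ is a polygon with one cusp. Gauss–Bonnet gives
$$\operatorname{Area}(F_e/\Gamma_e)=\begin{cases}\theta_e&\text{if $e$ is old},\\ \theta_e-2\pi&\text{otherwise}.\end{cases}\tag{7}$$

The link of $i$ is a 2-sphere with a spherical metric of area $G_i$ and cone angles $\theta_e$. Hence $G_i=4\pi+\sum_e(\theta_e-2\pi)$, summed over the edges at $s$ modulo $\Gamma_s$. Exactly $d_i/2+2$ of these edges are old. Substituting (7) proves the lemma. ∎

With $c=1$, formula (7) and Lemma 2 also prove Theorem A(2).

**Proposition 5.** *Put $u=\log t$.*

*(a) For $k$ in each parameter cone, $G_i$ is the restriction of an analytic function satisfying*
$$dG_i=\sum_{j\ne i}\mu_{ij}\,(du_j-du_i)-\beta_i\,dc.$$
*On the closed cone the coefficients are continuous, $\beta_i>0$ and $\mu_{ij}\ge0$. Moreover $\mu_{ij}>0$ whenever $ij$ is an edge of $T$. In particular $G_i$ is locally Lipschitz.*

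*(b) If $t'_i/t_i\ge t'_j/t_j$ for all $j$, then $G_i(t',c)\le G_i(t,c)$. The inequality is strict if $t'_i/t_i>t'_j/t_j$ for some neighbour $j$ of $i$ in $T$.*

*(c) $G_i(t,c)\to0$ uniformly as $c\,t_i/\min_jt_j\to\infty$.*

*Proof.* (a) On a parameter cone $\Pi(\mathcal D)$ we may compute $G_i$ with the cells of $\mathcal D$. Each $w_\sigma$ is linear in $k$ and timelike. The cells are nondegenerate and of fixed combinatorial type, so their angles are analytic near the closed cone.

In the interior of the cone, differentiate Lemma 4. Each $F_e$ is totally geodesic, so the variation of its area is the integral over its boundary of the outward conormal velocity. Cusps contribute nothing. Indeed, place $s+s'$ at infinity in the upper half-space. The planes $v_{s'}^\perp$ are then parallel and vertical, and $\Gamma_e$ translates along them. So the area above a fixed high horosphere is constant.

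Consider an edge of the roof. Let $n_1,n_2$ be the outward unit normals of its two faces, and let $\vartheta$ be the angle between them. By polarity, $\vartheta\in(0,\pi)$ is a face angle of one of the cones defining $G_i$. The two outward conormals sum to
$$\tan(\vartheta/2)\,(n_1+n_2).$$
Differentiating $\langle x,y_{s'}-b_{s'}s\rangle=0$ shows that the plane of $F_e$ has outward normal velocity $-h_s(x)\,db_{s'}/|v_{s'}|$. Therefore
$$dG_i=-\sum_{e=\{s,s'\}}\gamma_e\,db_{s'},\qquad \gamma_e=\frac1{|v_{s'}|}\int_{\partial F_e/\Gamma_e}\tan\frac\vartheta2\;h_s,$$
where the sum is taken modulo $\Gamma_s$.

Each $\gamma_e$ extends continuously and nonnegatively to the closed parameter cone, since the vertices $x_\sigma$ and the angles $\vartheta$ do. If $e$ is old, then $\gamma_e$ stays positive. This is because one period of $\partial F_e$ joins a point to its image under a nontrivial parabolic, and so has positive length. Finally, if $s'$ lies over $j$, then (4) gives
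$$db_{s'}=\frac{b_{s'}}c\,dc+c\,\frac{t_i}{t_j}(du_i-du_j).$$
This proves (a).

(b) Rescale so that $t'_i=t_i$, and hence $t'\le t$. Integrate (a) along the segment from $k$ to $k'$.

(c) A point of the roof is proportional to $x_0-zs$, where $x_0\in H_s$ is its orthogonal projection and $z\in(0,1)$ is the hyperbolic tangent of its distance from $H_s$. By (6),
$$z=\min_{s'\ne s}\frac{-\langle x_0,y_{s'}\rangle}{b_{s'}}.\tag{8}$$
So the roof is a graph over a subset of $H_s$. On each face $|\nabla z|^2-z^2=\langle y_{s'},y_{s'}\rangle/b_{s'}^2\le0$. The area element of the graph, relative to that of $H_s$, is therefore
$$\frac{\sqrt{1-z^2+|\nabla z|^2}}{(1-z^2)^{3/2}}\le(1-z^2)^{-3/2}.$$
By Lemma 4, it suffices to show that $\sup z\to0$.

Fix $\varepsilon>0$, and a fundamental domain for $\Gamma_s$ in $H_s$ made of $d_i$ ideal triangles. Near an ideal vertex $y_{s'}=s+s'$, formula (8) gives $z\le-\langle x_0,s+s'\rangle<\varepsilon$, for all $t$ and $c$. The rest of the domain is bounded. Fix one $s'$ over each $j\ne i$. The largest of the corresponding $b_{s'}$ is at least $c\,t_i/\min_jt_j$. So by (8), $z\to0$ uniformly on the bounded part. ∎

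## 5. Existence, uniqueness and convergence

The vector fields below are locally Lipschitz, and analytic on each parameter cone. The following lemma, of a type known for piecewise analytic systems (compare [S]), controls the surgeries. We denote time by $\tau$.

**Lemma 6.** *On a compact time interval, a trajectory of such a field consists of finitely many analytic arcs. Each lies in one parameter cone, and $\operatorname{Del}$ is constant in the interior of each arc.*

*Proof.* By compactness and time reversal, it suffices to treat a solution of $\dot u=Y(u)$ for small $\tau\ge0$. Near $u(0)$ there are finitely many cones. Each is defined by finitely many analytic inequalities in $u$. An analytic arc from $u(0)$ therefore initially stays in one cone.

Define the Picard iterates $u^0\equiv u(0)$ and $u^{n+1}=u(0)+\int_0^\tau Y(u^n)$. By induction, each is initially analytic and initially stays in one cone. Also $u-u^n=O(\tau^{n+1})$. Some cone $\Pi$ occurs for infinitely many $n$, so $\operatorname{dist}(u(\tau),\Pi)=O(\tau^n)$ for every $n$.

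Let $\tilde u$ solve the analytic equation belonging to $\Pi$, with $\tilde u(0)=u(0)$. By Gronwall's inequality, $u-\tilde u=O(\tau^n)$ for every $n$. So $\tilde u$ violates the inequalities of $\Pi$ by at most $O(\tau^n)$ for every $n$. Being analytic, it initially satisfies them. Hence $\tilde u$ solves the original equation, and $u=\tilde u$. Each inequality is then strict for all small $\tau>0$, or identically an equality. Apply Lemma 3. ∎

### Proof of Theorem B

*Uniqueness.* Suppose $\Omega(r')=\kappa\,\Omega(r)$, where by symmetry $\kappa\ge1$. If $r'/r$ is not constant, some vertex $i$ maximizes it and has a neighbour that does not. Proposition 5(b) gives $\Omega_i(r')<\Omega_i(r)$, a contradiction.

*Existence and convergence.* Put $q_i=\Omega_i/a_i$ and $u=\log r$, and consider
$$\dot u_i=q_i-\bar q,\qquad \bar q=\frac{\sum_jq_jr_j}{\sum_jr_j}.$$
For $a=\mathbf 1$ this is the normalized Yamabe flow. It preserves $\sum r_i$.

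At a vertex $j$ of smallest radius, Proposition 5(b) gives $\Omega_j(r)\ge\Omega_j(\mathbf 1)=\omega d_j$. At a vertex of largest radius, Proposition 5(c) shows that the solid angle tends to $0$ as $\operatorname{osc}u=\max u-\min u$ tends to infinity. Hence $\operatorname{osc}u$ decreases whenever it exceeds a constant depending only on $T$ and $a$. The solution therefore stays in a compact set and exists for all positive time.

By Lemma 6 and Proposition 5(a), outside a discrete set of times,
$$\dot q_i=\frac1{a_i}\sum_{j\ne i}\mu_{ij}(q_j-q_i).$$
So $\max q$ is nonincreasing and $\min q$ is nondecreasing.

Fix $\tau_0$, and put $f_i=q_i-\min q(\tau_0)$, which is nonnegative for $\tau\ge\tau_0$. By compactness there are $C,m>0$, independent of $\tau_0$, such that
$$\dot f_i\ge-Cf_i+mf_j\quad\text{for every edge $ij$ of $T$}.$$
Integrate successively along a shortest edge path, of length $n$, from a vertex maximizing $q(\tau_0)$ to $i$. This gives
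$$f_i(\tau_0+1)\ge e^{-C}\frac{m^n}{n!}\operatorname{osc}q(\tau_0).$$
Since $n<|V|$, we get $\operatorname{osc}q(\tau_0+1)\le(1-\delta)\operatorname{osc}q(\tau_0)$ for a fixed $\delta>0$. As $|\dot u_i|\le\operatorname{osc}q$, the solution converges exponentially fast. At the limit, $q$ is constant. ∎

### Proof of Theorem C

Write $t=\tanh r$ and $c_i=\cosh r_i$. Given $a$, use Theorem B to choose $t^0$ with $G_i(t^0,1)=\Lambda(a)a_i$ for all $i$.

*Injectivity.* Let $r\ne r'$. After interchanging them if necessary, $t'/t$ has a maximum greater than $1$, at some vertex $i$. Then $c_i'>c_i$, and
$$G_i(t',c'_i)\le G_i(t,c_i')<G_i(t,c_i).$$

*The image.* Suppose $\Omega^H(r)=a$, and let $i$ maximize $t/t^0$. Then $a_i<G_i(t,1)\le G_i(t^0,1)$, so $\Lambda(a)>1$.

Conversely, suppose $\Lambda(a)>1$. Consider the box $\varepsilon t_i^0\le t_i\le\tanh R$. For large $R$, Proposition 5(c) gives $\Omega_i^H<a_i$ whenever $r_i=R$. On the face $t_i=\varepsilon t_i^0$, Proposition 5(b) gives $\Omega_i^H\ge G_i(t^0,c_i)$, which exceeds $a_i$ for small $\varepsilon$. The Poincaré–Miranda theorem yields $r^*$ with $\Omega^H(r^*)=a$. By invariance of domain, $\Omega^H$ is a homeomorphism onto its image.

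*The flow.* With $u=\log t$, the equation is $\dot u_i=(\Omega_i^H-a_i)/c_i$. For large $R$ the bounds $r_i\le R$ are preserved, and always $\dot u_i\ge-a_i$. So the solution is global.

Suppose $\Lambda(a)>1$, and let $\rho=\max_i|u_i-u_i^*|$. Where $u_i-u_i^*=\rho>0$, we have
$$\Omega_i^H-a_i\le G_i(t^*,c_i)-G_i(t^*,c_i^*)<0.$$
The reverse inequalities hold where $u_i-u_i^*=-\rho$. Thus $\rho$ is nonincreasing and the solution stays in a compact set. There $\beta_i$ is bounded below, and $|c_i-c_i^*|$ is comparable to $|u_i-u_i^*|$. Hence $\dot\rho\le-\delta\rho$ almost everywhere, for some $\delta>0$.

Suppose $\Lambda(a)\le1$, and let $\rho=\max_i(u_i-\log t_i^0)$. At a maximizing vertex,
$$\Omega_i^H-a_i\le G_i(t^0,c_i)-G_i(t^0,1)<0.$$
If $\rho$ were bounded below, then $c_i$ would be bounded away from $1$ at such vertices, and $\dot\rho$ would be bounded above by a negative constant. This is impossible, so $\rho\to-\infty$ and $r\to0$.

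Finally, $4\pi\Lambda(4\pi\mathbf 1)=4\pi-K_T$, which gives the zero curvature criterion. ∎

## 6. The Regge action: proof of Theorem D

Take $t=r$ and $c=1$. Define
$$\widetilde N=\{x\in\mathbb H^3:h_s(x)\ge0\text{ for all }s\},\qquad N=\widetilde N/\Gamma,\qquad \varphi_r=\min_s r_sh_s.$$
The minimum is locally over finitely many $s$, because $\mathcal S\subset\mathbb Z^4$. Note that $h_s=\sinh\operatorname{dist}(\cdot,H_s)$ on $\widetilde N$.

By Lemma 1 and (F3), $\widetilde N\subset U$. Its part in a chamber lies in the regular ideal octahedron with vertices $s_\alpha+s_\beta$. So $N$ has finite volume, with a cusp for each edge of $T$. (Such octahedral manifolds appear in [CFMP].) In the cusp of an old edge $\{s,s'\}$ we have $h_s+h_{s'}\to0$, and so $\varphi_r\to0$.

**Lemma 7.** *Write $A_e=\operatorname{Area}(F_e/\Gamma_e)$. Summing over the edges of $X/\Gamma$, we have*
$$\sum_e\ell_eA_e=3\int_N\varphi_r+\pi\sum_id_ir_i,\tag{9}$$
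$$\mathcal E(r)=4\pi\sum_ir_i-3\int_N\varphi_r,\tag{10}$$
$$\operatorname{Vol}(g_r)\le\tfrac12(\sup\varphi_r)^2\sum_e\ell_eA_e.\tag{11}$$

*Proof.* The region $D_s$ where $\varphi_r=r_sh_s=-\langle\cdot,p_s\rangle$ is bounded by $H_s$ and the roof of $s$. There $\Delta\varphi_r=3\varphi_r$. Apply the divergence theorem on $D_s/\Gamma_s$. The gradient is bounded, so the cusps contribute nothing.

On $H_s$ the outward derivative is $-r_s$. On $F_e$, with $e=\{s,s'\}$, the outward unit normal of $D_s$ is $(p_{s'}-p_s)/\ell_e$. So the outward derivatives from the two sides sum to $\ell_e$. Summing over $V$ gives (9). By (7),
$$\mathcal E=2\pi\sum_i(d_i/2+2)r_i-\sum_e\ell_eA_e,$$
and (10) follows.

For (11), consider a flag $e\subset f\subset\sigma$ consisting of an edge, a 2-face and a cell. Let $n$ be the inward unit normal of $e$ in $f$, and $\xi$ that of $f$ in $\sigma$. Cut each cell into signed pyramids from its centre $o$, and each 2-face into signed triangles from the projection of $o$. The signed heights are $-\langle\nu_e,\xi\rangle$ and $-\langle\nu_e,n\rangle$. Hence
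$$\operatorname{Vol}(g_r)=\frac16\sum_{e\subset f\subset\sigma}\ell_e\langle\nu_e,n\rangle\langle\nu_e,\xi\rangle,$$
where flags are counted modulo $\Gamma$.

On $F_e$, the function $\varphi=\varphi_r$ equals $-\langle\cdot,\nu_e\rangle$. The side of $F_e$ dual to $f$ has outward conormal $n$, so $\partial_n\varphi=-\langle\nu_e,n\rangle$ along it. At its endpoint $x_\sigma$, this side has outward unit tangent $\xi$. Since $\varphi''=\varphi$ along geodesics, the integral of $\varphi$ over the side is the sum of $-\langle\nu_e,\xi\rangle$ over its two endpoints. Thus, for fixed $e$,
$$\sum_{f,\sigma}\langle\nu_e,n\rangle\langle\nu_e,\xi\rangle=\int_{\partial F_e/\Gamma_e}\varphi\,\partial_n\varphi=\int_{F_e/\Gamma_e}\big(|\nabla\varphi|^2+2\varphi^2\big),$$
with the gradient taken within $F_e$. There $|\nabla\varphi|^2=\varphi^2+\langle\nu_e,\nu_e\rangle\le\varphi^2$. This gives (11). ∎

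*Proof of Theorem D.* The manifold $N$ does not depend on $r$, and $\varphi_r(x)$ is a minimum of linear functions of $r$. So $\mathcal E$ is convex by (10).

If $\mathcal E$ is affine on a segment $[r,r']$, then at each $x$ some $s$ realizes the minimum for both $r$ and $r'$. The regions $D_s$ for $r$ and $r'$ then agree. By Lemma 4, $\Omega(r)=\Omega(r')$, so $r$ and $r'$ are proportional. Thus $\mathcal E$ is strictly convex on the open simplex $\sum r_i=1$.

On this simplex $\varphi_r\le\varphi_{\mathbf 1}$, which tends to $0$ in the cusps. On any compact part of $N$ we have $\varphi_r\le C\min_jr_j$. Hence $\sup\varphi_r\to0$ as $r$ approaches the boundary of the simplex. By Lemma 7, $\mathcal E\to4\pi$ and $\operatorname{Vol}(g_r)\to0$ there.

Since $\mathcal E<4\pi$ in the interior, it has an interior minimum, which is unique. The continuous, scale invariant function $\mathcal E/\operatorname{Vol}^{1/3}$ tends to $+\infty$ at the boundary, so it also attains its minimum. ∎

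## 7. Surgery is necessary: proof of Proposition E

Consider a Euclidean Cooper–Rivin tetrahedron $ijlm$, and put $k=1/r$. By [G1, §3], the derivative of the solid angle at $i$ with respect to $r_j$ is a positive multiple of
$$k_i(k_j+k_l+k_m)+k_j(k_i+k_l+k_m)-(k_l-k_m)^2.$$
This is positive if $r_i$ is the smallest radius. The nondegeneracy condition $(\sum k)^2>2\sum k^2$ defines a convex set of positive $k$. Integrating along the segment from $(k_i,k_i,k_i,k_i)$ shows that the solid angle at a smallest ball is at least $\omega$.

By Walkup [W], for every sufficiently large $n$, the manifold $M$ has a triangulation with $n$ vertices in which any two vertices are adjacent. Take $n\ge27$, so that each vertex lies in $2n-6\ge48$ tetrahedra. Subdivide one tetrahedron into four by adding a vertex.

In any Cooper–Rivin packing of this triangulation, the new vertex has total solid angle less than $8\pi$. An original vertex whose radius is smallest among the original vertices has total solid angle at least $47\omega>8\pi$. So the curvature is not constant. ∎
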